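\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
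\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{no}[theorem]{\S}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Everywhere asymptotics for Siegel-Veech transforms]{Everywhere asymptotics for Siegel-Veech transforms without relative deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Eskin and Masur, the number of saddle connections of length at most $R$ on almost every translation surface is asymptotic to a constant times $R^2$. It is a long-standing problem whether this holds for every surface. We prove that it does whenever the orbit closure of the surface has no relative deformations. This covers all translation surfaces with a single cone point, all quadratic differentials with singularities of odd order, and the billiard in every rectilinear polygon.

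The count is deduced from the equidistribution of large circles in orbit closures, with no averaging over the radius. The proof rests on an entropy argument for horocycle invariant measures, which exploits the linearity of period coordinates and the harmonicity of the period map.
\end{abstract}

\maketitle

\section{Introduction}

Much of the interest in Siegel transforms comes from counting problems. A Siegel formula computes an average over a dynamical system, and one hopes that this average governs each of the point sets of which the system is made. Bj\"orklund and Hartnick \cite{BH} have placed such formulas in the framework of transverse dynamical systems, where the point sets are the hitting time sets of a cross section.

For homogeneous systems, mixing and Ratner's theorems often lead from the average to a statement about every single hitting time set. For the best known non-homogeneous example, the Siegel-Veech transform, such a statement has in general been available only almost everywhere, or after an additional averaging. This is a real restriction, since the surfaces which come from billiards typically form a null set. In this article we remove it for all surfaces whose orbit closure has no relative deformations. More specifically, we
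\begin{itemize}
\item prove a rigidity theorem for families of horocycle invariant measures on such orbit closures;
\item deduce that large circles in the orbit of any such surface equidistribute;
\item conclude that every hitting time set has an asymptotic density, given by the Siegel constant of its orbit closure.
\end{itemize}
Orbit closures with relative deformations are not covered, see Remark \ref{RemRel}.

\subsection{Hitting times on translation surfaces}
Throughout, $G=\SL_2(\R)$, logarithms are to base $2$, and
\[
g_t=\begin{pmatrix}2^t&0\\0&2^{-t}\end{pmatrix},\quad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad \bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad k_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\]
We set $U=\{u_s\}$ and $P=\{g_tu_s\}$.

\begin{no}
Let $\cH$ be a stratum of translation surfaces of area one, with underlying surface $\Sigma$ and set $Z$ of singular or marked points. For $x\in\cH$ let $\Hol(x)\subset\R^2$ be the set of holonomy vectors of saddle connections. In the language of \cite[Subsection 6.2]{BH}, this is the hitting time set of the $(G,U)$-cross section $\{x\mid (1,0)\in\Hol(x)\}$, whose Siegel-Radon transform is the \emph{Siegel-Veech transform} $Sf(x)=\sum_{v\in\Hol(x)}f(v)$.

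By \cite{EMi,EMM}, the orbit closure $\cM=\overline{Gx}$ is an affine invariant submanifold and carries a canonical ergodic probability measure $\mu$. Veech's Siegel formula \cite{V2} reads
\[
\int Sf\dd\mu=c(\cM)\int_{\R^2}f\qquad(f\in C_c(\R^2\setminus\{0\})).
\]
We say that $\cM$ has \emph{no relative deformations} if the projection $H^1(\Sigma,Z)\to H^1(\Sigma)$ is injective on its tangent space.
\end{no}

\begin{mainthm}[Quadratic asymptotics]\label{ThmA}
Let $x$ be any translation surface of area one whose orbit closure $\cM$ has no relative deformations. Then
\[
\lim_{R\to\infty}\frac{|\{v\in\Hol(x)\mid |v|\le R\}|}{\pi R^2}=c(\cM).
\]
The same holds, with the corresponding Siegel constants, if saddle connections or maximal cylinders are counted with multiplicity.
\end{mainthm}

\begin{example}
The hypothesis holds for \emph{every} surface in each of the following classes.
\begin{enumerate}[(i)]
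\item Surfaces in the minimal strata $\cH(2g-2)$, since there $|Z|=1$.
\item Holonomy double covers of quadratic differentials whose zeros and poles have odd order. Here the deck involution fixes $Z$ pointwise, so that anti-invariant relative classes inject into absolute cohomology.
\item Unfoldings of rectilinear polygons, which are a special case of (ii). Thus in every such polygon the numbers of periodic bands and of generalized diagonals have quadratic asymptotics. For almost all side lengths this is due to Athreya, Eskin and Zorich \cite{AEZ}.
\end{enumerate}
\end{example}

\subsection{Large circles and horocycle invariant measures}
Theorem \ref{ThmA} is a consequence of the following result.

\begin{mainthm}[Equidistribution of circles]\label{ThmB}
Assume that $\cM=\overline{Gx}$ has no relative deformations. Then for all $f\in C_b(\cH)$ and $\varphi\in L^1([0,2\pi])$,
\[
\lim_{t\to\infty}\int_0^{2\pi}f(g_tk_\theta x)\varphi(\theta)\dd\theta=\int f\dd\mu\cdot\int_0^{2\pi}\varphi(\theta)\dd\theta.
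\]
\end{mainthm}

\begin{no}
Limits of large circles are $U$-invariant. No classification of $U$-invariant measures is known, and the horocycle flow on strata behaves very differently from a homogeneous unipotent flow \cite{CSW,CKS}. We therefore consider all limits at once. Let $\ell(x)$ be the maximum of $2$ and the inverse length of a shortest saddle connection of $x$.
\end{no}

\begin{definition}
A non-empty, compact, convex set $\cF$ of $U$-invariant probability measures on $\cM$ is \emph{admissible} if $g_t\cF=\cF$ for all $t\in\R$, if $\sup_{\nu\in\cF}\int\ell\dd\nu<\infty$, and if $\mu$ is the only $P$-invariant element of $\cF$.
\end{definition}

\begin{mainthm}[Rigidity]\label{ThmC}
If $\cM$ has no relative deformations, then $\{\mu\}$ is the only admissible set.
\end{mainthm}

\subsection{Earlier work}
\begin{no}
Masur \cite{Ma} proved quadratic upper bounds for every surface. Exact asymptotics were obtained by Veech \cite{V1} for lattice surfaces and by Eskin and Masur \cite{EMa} for almost every surface; see \cite{NRW} for an error term. They are also known for branched covers of lattice surfaces \cite{EMS,EMWM} and in the eigenform loci of genus two \cite{BSW}. All of these everywhere results concern orbit closures of rank one and rely on homogeneous dynamics or its methods.

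For an arbitrary surface, Eskin, Mirzakhani and Mohammadi \cite{EMM} established Theorems \ref{ThmA} and \ref{ThmB} after an additional average over $\log R$, respectively $t$. Forni \cite{Fo2} improved this to convergence outside a set of times of density zero. As far as we know, Theorem \ref{ThmA} is new already in $\cH(2)$.
\end{no}

\begin{no}
Our proof passes from positive dimension to almost full dimension, and from there to equidistribution. This scheme comes from homogeneous dynamics \cite{BFLM,LMW,BeH}, and its last step has been carried out in strata by Sanchez \cite{Sa}. We use neither an arithmetic closing lemma nor a projection theorem. Instead there are three ingredients.
\begin{enumerate}[(1)]
\item Measures in $\cF$ have uniformly positive dimension transverse to the $G$-orbits. This is an argument of Margulis function type, as in \cite{EMM,LMW}, which we arrange so that no constant factors are lost.
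\item At most times they have almost full dimension. Here we compare stable and unstable entropy along the subspace spanned by the stable conditional measures. That idea is due to Eskin and Mirzakhani \cite[Section 13]{EMi}. We implement it at a finite scale, with local entropy averages in the spirit of \cite{HS}.
\item Dimension, once gained, is not lost. This plays the role of the subcritical estimate of B\'enard and He \cite{BeH}. We derive it from the harmonicity of the period map, which also underlies \cite{Fo1}, and from a convexity principle for submodular functions familiar from discrete convex analysis \cite{Mu}.
\end{enumerate}
\end{no}

\begin{remark}\label{RemRel}
In the presence of relative deformations there can be invariant subbundles which contain the tautological plane properly. Then Lemma \ref{Growth} fails, and step (1) would be needed transverse to larger foliations. We do not obtain this, nor any rate of convergence.
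\end{remark}

\subsection{Organization of the article}
Section \ref{SecPrelim} collects the results which we quote and sets up an entropy formalism. Sections \ref{SecTransverse}, \ref{SecTypical} and \ref{SecPersist} carry out the steps (1), (2) and (3). Theorems \ref{ThmC}, \ref{ThmB} and \ref{ThmA} are deduced, in this order, in Section \ref{SecProofs}.

\section{Orbit closures and their entropy}\label{SecPrelim}

\subsection{Background}
\begin{no}
Fix $\cM$ without relative deformations and an admissible set $\cF$. Let $X$ be a connected component of the normalization of $\cM$ in a finite manifold cover of $\cH$. The measure $\mu$ lifts to an ergodic measure on $X$, and the $U$-invariant probability measures on $X$ which project into $\cF$ form an admissible set, which surjects onto $\cF$. We keep the names $\mu$ and $\cF$ for these lifts. The letters $C$ and $c$ denote positive constants which depend only on $X$ and $\cF$.

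Period coordinates identify $X$ locally with the quadric
\[
\{(a,b)\in V\times V\mid\langle a,b\rangle=1\}.
\]
Here $V\subset H^1(\Sigma;\R)$ is a flat subspace of dimension $d$, so that $X$ has dimension $D=2d-1$. The transition maps are of the form $(a,b)\mapsto(Aa,Ab)$, and $G$ acts by $g_t(a,b)=(2^ta,2^{-t}b)$, $u_s(a,b)=(a+sb,b)$ and so on. The space $V$ is symplectic and invariant under the Hodge star \cite{AEM,Fi1}, and $\mu$ is a multiple of the measure induced by the symplectic volume.

All norms on $V$ are Hodge norms. We write $\Pi(x)=\R a+\R b$ for the tautological plane, $V^0_x$ for its orthogonal complement, and $A(g,x):V_x\to V_{gx}$ for parallel transport. Recall that $\|A(g,x)^{\pm1}\|\le\|g\|$ and $\ell(gx)\le\|g\|\ell(x)$.
\end{no}

\begin{no}\label{Quoted}
We use the following published results.
\begin{enumerate}[(Q1)]
\item Ergodic $P$-invariant probability measures are affine, and there are countably many affine invariant submanifolds \cite{EMi,EMM}. For each of them, say $\cM'$, there is a function which tends to infinity near $\cM'$ and whose averages over the circles $\theta\mapsto g_tk_\theta x$, $t\ge0$, are bounded for each $x\notin\cM'$ \cite[Proposition 2.13]{EMM}.
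\item There is $\kappa>0$ such that $\sup_{t\ge0}\int\ell(g_tk_\theta x)^{1+\kappa}\dd\theta<\infty$ for every $x$ \cite[Theorem 5.2]{EMa}. There is a compact set $X_0$ with the following property: the set of $s\in[-1,1]$ for which $g_{t'}u_sx\in X_0$ for less than half of the times $t'\in[0,t]$ has measure at most $C\ell(x)^C2^{-ct}$ \cite{At,AAE}.
\item There is a continuous function $\Lambda<1$ with $\log\|A(g_t,x)^{\pm1}|_{V^0}\|\le\int_0^t\Lambda(g_{t'}x)\dd t'$ \cite{Fo1}. In particular, the top Lyapunov exponent $\lambda_2$ of $V^0$ is less than $1$.
\item If $d>2$, then $\lambda_2>0$ \cite{Fi2}, and the algebraic hull of the $G$-cocycle on $V^0$ is $\Sp(V^0)$ \cite{EFW}.
\item For an irreducible integrable $G$-cocycle over $(X,\mu)$, every $P$-invariant probability measure on the projective bundle which projects to $\mu$ is carried by the top Lyapunov subspace \cite{BEW}.
\item If $f\in C_c^\infty(\cH)$ and $f_0=f-\mu(f)$, then $|\langle gf_0,f_0\rangle_{L^2(\mu)}|\le C_f\|g\|^{-c}$ for all $g\in G$ \cite{AG}.
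\end{enumerate}
\end{no}

\begin{lemma}\label{Basic}
\begin{enumerate}[(i)]
\item As $R\to\infty$, the averages $\frac1R\int_0^Rg_T\nu\dd T$ tend to $\mu$, uniformly in $\nu\in\cF$.
\item If $d=2$, then $\cF=\{\mu\}$. If $d>2$, then no $\nu\in\cF$ gives positive mass to a $G$-orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
Every limit point in (i) is a $P$-invariant element of $\cF$. For (ii), recall that by \cite{Ra} a finite ergodic $U$-invariant measure on a $G$-orbit is periodic or $G$-invariant. If $y$ is $U$-periodic, then $g_{-t}y$ diverges as $t\to\infty$. Since $\cF$ is tight, periodic points form a $\nu$-null set. This settles the case $d=2$. If $d>2$, then $G$-orbits are $\mu$-null, and a $G$-invariant part of $\nu$ on an orbit would contradict (i).
\end{proof}

From now on we assume that $d>2$. For $E\subset V^0_x$ we write $\chi_t(x,E)$ for the logarithm of the factor by which $A(g_t,x)$ expands volumes in $E$. Then $|\chi_t|\le dt$, and $\chi_t$ vanishes for $E=0$ and $E=V^0$.

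\begin{lemma}\label{Growth}
Let $X_t$ be the open set of all $x$ such that $\int_0^1\chi_t(u_sx,E)\dd s>\lambda_2t/2$ for every subspace $0\ne E\subsetneq V_x^0$. Then $\mu(X_t)\to1$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Otherwise there are $t\to\infty$, sets $Y_t$ whose measure is bounded below, and measurable fields $E(x)$ on $Y_t$, of a fixed dimension $j$, which violate the inequality. Let $x$ be distributed according to the normalized restriction of $\mu$ to $Y_t$, and let $s\in[0,1]$ and $t'\in[0,t]$ be uniform. A limit of the laws of $g_{t'}u_s(x,E(x))$ is a $P$-invariant probability measure on the Grassmann bundle with $\int\chi_1\le\lambda_2/2$. Its projection to $X$ is dominated by a multiple of $\mu$, hence equals $\mu$.

Now decompose $\bigwedge^jV^0$ into its primitive summands. These are irreducible by (Q4), and all but the trivial one have top exponent at least $\lambda_2$. As $0<j<d-2$, a decomposable vector does not lie in the trivial summand. By (Q5) it almost surely grows with exponent at least $\lambda_2$, which is a contradiction.
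\end{proof}

\subsection{Partitions}
\begin{no}\label{Charts}
By (Q2), every $x$ can be moved into $X_0$ by some $g$ with $\|g\|\le\ell(x)^C$. Near $X_0$ there are period charts of a fixed radius, in which $y$ and $y+w$ are related by a piecewise affine map with derivative $1+O(\|w\|)$. We transport these charts back by $g^{-1}$ and use the quasiconformal quasi-invariance of the Hodge norm. This shows that period coordinates are injective on the ball of radius $\ell(x)^{-C}$ around $x$, and that on this ball the Hodge norm and $\ell$ change by factors $1+O(\ell(x)^C\|w\|)$.

Fix an exponent $C_0$ which is much larger than these. Using a maximal separated set, we partition $X$ into \emph{cells}, each contained in a ball of radius $O(\ell(z)^{-C_0})$ around a centre $z=(a_z,b_z)$, such that these balls have bounded overlap. By comparison of volumes, at most $CL^C$ cells meet $\{\ell\le L\}$.

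On the cell with centre $z$ we use an orthonormal basis of $V_z$, and dyadic cubes of side $2^{-r}\ell(z)^{-C_0}$. We call them \emph{cubes of level $r$}; a real level is rounded down. Let $\cB_r(x)$ consist of the cell of $x$ and the cube of level $r$ containing $(a,b)$. We set $H(\nu,r)=H_\nu(\cB_r)$. We also use the projective coordinates
\[
\alpha=a/\langle a,b_z\rangle\quad\text{and}\quad\beta=b/\langle a_z,b\rangle,
\]
which range over affine spaces of dimension $d-1$. The cubes of level $r$ containing them are denoted by $\alpha_r(x)$ and $\beta_r(x)$. Within a cell, $\alpha$ and $\beta$ are constant along $g_t$, while $u_s$ fixes $\beta$ and moves $\alpha$ along the projective line $\Pi$.
\end{no}

\begin{no}\label{Essentially}
Let $x$ and $x'$ be random points with laws in $\cF$. We say that a random variable $\xi'$ \emph{essentially determines} $\xi$ if its value leaves at most $(\ell(x)\ell(x'))^C$ possibilities for $\xi$. Since $\int\log\ell\dd\nu$ is bounded on $\cF$, this implies $H(\xi\mid\xi')=O(1)$. Thus distortions which are polynomial in $\ell$ change entropies only by $O(1)$, and we suppress them when we count cubes. For example, for $\nu\in\cF$, $r\le r'$ and $g\in G$,
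\begin{equation}\label{Crude}
\begin{gathered}
H(\nu,0)=O(1),\qquad H(\nu,r')\le H(\nu,r)+D(r'-r)+O(1),\\
H(g\nu,r)=H(\nu,r)+O(1+\log\|g\|).
\end{gathered}
\end{equation}
We write $I(\,\cdot\,;\,\cdot\mid\cdot\,)$ for conditional mutual information.
\end{no}

\section{Transverse non-concentration}\label{SecTransverse}

\subsection{Transverse masses}
\begin{no}
For $y\in X$ let $\fn_y=V_y^0\times V_y^0$, and let $B_\delta=B_\delta(y)$ be the ball of radius $\delta$ in $\fn_y$. Its volume $|B_\delta|$ does not depend on $y$. Each $g\in G$ induces a volume preserving map $\fn_y\to\fn_{gy}$ of norm at most $\|g\|^2$.

For $\|w\|\le\ell(y)^{-C_0}$ let $y\oplus w$ be the surface $y+w$, rescaled to area one. Then $g(y\oplus w)=gy\oplus gw$ whenever both sides are defined. The symplectic Hermitian space $V_y$ with its vectors $a,b$ is the same for all $y$ up to isomorphism. Linear algebra therefore gives the following, with uniform constants.
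\begin{enumerate}[(N1)]
\item If $z=y\oplus w$, then $y=z\oplus w'$ with $w'=-w+O(\|w\|^2)$.
\item If $\|w\|,\|w_1\|\le\rho$, then $(y\oplus w)\oplus w_1=h(y\oplus w_2)$ with $h\in G$, $h=1+O(\rho^2)$ and $w_2=w+w_1+O(\rho^2)$.
\item The map $(g,w)\mapsto g(y\oplus w)$ is a local diffeomorphism. For a suitable Haar measure on $G$, it pulls $\mu$ back to $(1+O(\|w\|))\dd g\dd w$.
\end{enumerate}
\end{no}

\begin{lemma}\label{Expansion}
There is $c_0>0$ such that for all $x\in X$, $0\neq w\in\fn_x$ and $t\ge0$,
\[
\Leb\{s\in[-1,1]\mid\|g_tu_sw\|\le2^{c_0t}\|w\|\}\le C\ell(x)^C2^{-c_0t}.
\]
\end{lemma}
\begin{proof}
Let $w=(w_1,w_2)$. Outside a set of $s$ of measure $O(2^{-c_0t})$ we have $\|w_1+sw_2\|\ge2^{-c_0t}\|w\|$. By (Q2) and (Q3), outside a set of measure $C\ell(x)^C2^{-ct}$ the map $2^tA(g_t,u_sx)$ expands all vectors of $V^0$ by at least $2^{ct}$. It remains to take $c_0$ small.
\end{proof}

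\begin{construction}
For $\nu\in\cF$ let $\nu^y$ be the pullback of $\nu$ under the map in (N3). It is invariant under left translations by $U$. By \S\ref{Charts},
\begin{equation}\label{MassBound}
\nu^y(\Omega\times\fn_y)\le C_\Omega\,\ell(y)^C\quad\text{for every compact }\Omega\subset G.
\end{equation}
Let $\psi_0(s)=\max(0,1-|s|)$. Define a Lipschitz function on $G$ by $\psi(u_sg_\tau\bar u_\sigma)=\psi_0(s)\psi_0(\tau)\psi_0(\sigma)$, and by zero elsewhere. The \emph{transverse mass} of $B\subset\fn_y$ is
\[
m^\nu_y(B)=\int\psi(g)1_B(w)\dd\nu^y(g,w).
\]
Put $\vartheta(m)=m/(1+m)$ and $\Theta(m)=m\vartheta(m)$. Then $\vartheta$ is increasing, $1$-Lipschitz and bounded by $1$, and $\Theta$ is convex. We measure transverse concentration by
\[
\cE(\nu,\delta)=\int_X\int_G\psi(g)\,\vartheta\big(m^\nu_{g^{-1}x}(B_\delta)\big)\dd g\dd\nu(x).
\]
\end{construction}

\begin{proposition}\label{Frostman}
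We have $\cE(\nu,\delta)\le C\delta^c$ for all $\nu\in\cF$ and $\delta\in(0,1)$.
\end{proposition}

The proof needs two lemmas. The first says that transverse masses are exact averages of transverse masses at an earlier time.

\begin{lemma}\label{Averaging}
Let $t\in\mathbb N$. For $j\in\mathbb Z$ with $|j|<4^t$ put $p_j=4^{-t}\psi_0(4^{-t}j)$ and $q_j=\bar u_jg_{-t}$. Then $\sum_jp_j=1$ and $\|q_j\|\le2^{t+1}$. If $B\subset\fn_z$ and all the sets $q_jB$ lie in the domain of $\oplus$, then
\[
m_z^{g_t\nu}(B)=\sum_jp_j\,m^\nu_{q_jz}(q_jB).
\]
\end{lemma}
\begin{proof}
With $y=g_{-t}z$, the left-hand side is $\int\psi(g_tgg_{-t})1_{g_{-t}B}(w)\dd\nu^y(g,w)$. For $g=u_sg_\tau\bar u_\sigma$ we have
\[
\psi(g_tgg_{-t})=\psi_0(4^ts)\psi_0(\tau)\psi_0(4^{-t}\sigma).
\]
By $U$-invariance we may replace $\psi_0(4^ts)$ with $4^{-t}\psi_0(s)$. Moreover, $4^{-t}\psi_0(4^{-t}\sigma)=\sum_jp_j\psi_0(\sigma-j)$. We obtain $\sum_jp_j\int\psi(g\bar u_{-j})1_{g_{-t}B}(w)\dd\nu^y$, which is the right-hand side.
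\end{proof}

\begin{no}
Let $\delta$ be small, and let $t=\lfloor c_1\log(1/\delta)\rfloor$. We take $c_1>0$ so small that all factors $2^{Ct}$ in the next proof are at most $\delta^{-1/10}$. For $\|q\|\le2^{t+1}$ and a Borel set $Y\subset\{\ell\le2^{2t+1}\}$ put
\[
B^q(y)=qB_\delta(q^{-1}y),\qquad\cI(\nu,q,Y)=\frac1{|B_\delta|}\int_Y\Theta\big(m^\nu_y(B^q(y))\big)\dd\mu(y).
\]
\end{no}

\begin{lemma}\label{Unfolding}
\begin{enumerate}[(i)]
\item We have
\[
\cI(\nu,q,Y)\le\iint\psi(g)\,\vartheta\big(m^\nu_{g^{-1}x}(3B^q(g^{-1}x))\big)\dd g\dd\nu(x)+O(\delta^{1/2}).
\]
\item If $0<c_2\le1/4$ and $Y=\{\ell\le2^t\}$, then $\cI(\nu,1,Y)\ge\cE(\nu,\delta^{1+c_2})-O(\delta^{c_2}+2^{-t})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ellipsoid $B^q(y)$ has volume $|B_\delta|$, and its semi-axes lie between $4^{-t-1}\delta$ and $4^{t+1}\delta$. By \S\ref{Charts}, it changes by a factor at most $1+O(\delta^{1/2})$ when $y$ is replaced with $y\oplus w$ for $w\in 3B^q(y)$. We write $\Theta(m)=m\vartheta(m)$, insert the definition of the first factor, and integrate over $x=g(y\oplus w)$ last. By (N1) and (N3),
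\[
\cI(\nu,q,Y)=\iint\frac{\psi(g)}{|B_\delta|}\int_{B^q(z)}1_Y(y)\,\vartheta\big(m^\nu_y(B^q(y))\big)\dd w\dd g\dd\nu(x)+O(\delta^{1/2}),
\]
where now $z=g^{-1}x$ and $y=z\oplus w$.

By (N2), each point of $y\oplus B^q(y)$ has the form $h(z\oplus w_2)$ with $w_2\in3B^q(z)$ and $h=1+O(\delta)$. As $\psi$ is Lipschitz, \eqref{MassBound} yields $m^\nu_y(B^q(y))\le m^\nu_z(3B^q(z))+O(\delta^{1/2})$. This proves (i).

If $q=1$ and $\|w\|\le(1-2\delta^{c_2})\delta$, then the same argument shows that $m^\nu_y(B_\delta)\ge m^\nu_z(B_{\delta^{1+c_2}})-O(\delta^{1/2})$. These $w$ fill a proportion $1-O(\delta^{c_2})$ of the ball. Finally, $y\in Y$ unless $\ell(x)\ge2^t/C$, and the latter has probability $O(2^{-t})$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Frostman}]
Let $c_2=c_0c_1/4$, $\delta'=\delta^{1+2c_2}$ and $Y=\{\ell\le2^t\}$. By Lemma \ref{Averaging}, Jensen's inequality and the invariance of $\mu$,
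\[
\cI(g_t\nu,1,Y)\le\sum_jp_j\,\cI(\nu,q_j,q_jY).
\]
We apply Lemma \ref{Unfolding} to both sides and discard the points with $\ell(x)>L$, where $L=\delta^{-c_3}$ and $c_3$ is still to be chosen. This gives
\begin{equation}\label{Step}
\cE(g_t\nu,\delta^{1+c_2})\le\cE(\nu,\delta')+\max_je_j+O(\delta^{c_2}+2^{-t}+L^{-1}),
\end{equation}
where
\[
e_j=\sup_{\ell(x)\le L}\int\psi(g)\,m^\nu_{g^{-1}x}\big(3B^{q_j}(g^{-1}x)\setminus B_{\delta'}\big)\dd g.
\]
Note that $m^\nu_{g^{-1}x}(B)=\int\psi(g'g)1_B(g^{-1}w)\dd\nu^x(g',w)$. If $g=u_sg_\tau\bar u_\sigma\in\supp\psi$, then $q_j^{-1}g^{-1}g'' $ is bounded for $g''=(g_tu_{-s})^{-1}$. Hence a vector $w$ contributes to $e_j$ only if $\|w\|\ge\delta'/C$ and $\|g_tu_{-s}w\|\le C\delta$. By Lemma \ref{Expansion} and the choice of $c_2$, for fixed $w$ this confines $s$ to a set of measure $CL^C2^{-c_0t}$. Together with \eqref{MassBound} we get $e_j\le CL^C2^{-c_0t}$, which is $O(\delta^c)$ if $c_3$ is small.

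Let $\bar\cE(\delta)=\sup_{\nu\in\cF}\cE(\nu,\delta)$. Since $g_t\cF=\cF$, we deduce from \eqref{Step} that $\bar\cE(\delta)\le\bar\cE(\delta^{1+c})+C\delta^c$ for small $\delta$. By iteration it suffices to show that $\bar\cE(\delta)\to0$ as $\delta\to0$. If this fails, then by tightness there are $\nu_i\in\cF$, $\delta_i\to0$ and a bounded sequence $y_i$ with $m^{\nu_i}_{y_i}(B_{\delta_i})\ge c$. A limit point of the $\nu_i$ then gives positive mass to a $G$-orbit, contrary to Lemma \ref{Basic}.
\end{proof}

\subsection{The unstable coordinate}
Invariance under $U$ forces $\alpha$ to have dimension at least one. We can now improve on this.

\begin{corollary}\label{AlphaDim}
There is $\eps_0>0$ with the following property. For every $\eta>0$, all large $N$ and all $\nu\in\cF$, the atoms of the partition by cells and $\alpha_N$ which have mass greater than $2^{-(1+\eps_0)N}$ have total mass at most $\eta$.
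\end{corollary}
\begin{proof}
By tightness it suffices to consider a single cell, and constants may depend on it. Two points $x,x'$ in a small neighbourhood of the cell satisfy $x'=g(x\oplus w)$, with $g$ close to $1$ and $\|w\|\asymp\dist(\Pi(x),\Pi(x'))$. By Proposition \ref{Frostman} and \eqref{MassBound}, the pairs for which this distance is at most $\delta$ have $\nu\otimes\nu$-measure $O(\delta^c)$.

Fix such a pair, and let $s,s'$ be independent and uniform in a short interval. Then $\alpha(u_sx)$ and $\alpha(u_{s'}x')$ move along the lines $\Pi(x)$ and $\Pi(x')$. They lie in the same cube of level $N$ with probability
\[
O\big(2^{-N}\min\{1,\,2^{-N}/\dist(\Pi(x),\Pi(x'))\}\big).
\]
By $U$-invariance, the sum of the squared masses of the atoms in the cell is therefore $O(2^{-(1+2\eps_0)N})$ for some $\eps_0>0$. Now apply Markov's inequality.
\end{proof}

\section{Large entropy at most times}\label{SecTypical}

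We call $\nu\in\cF$ \emph{smooth} if $\nu=\int_0^1g_\sigma\nu_0\dd\sigma$ for some $\nu_0\in\cF$. The aim of this section is the following result.

\begin{proposition}\label{Typical}
For every $\eta>0$ there is $K\ge1$ such that the following holds for all large integers $N_0$ and all smooth $\nu\in\cF$. There are $N\in[N_0,KN_0]$ and $T\in[0,N_0^{3/2}]$ with
\[
H(g_T\nu,N)\ge(D-C\eta)N.
\]
\end{proposition}

\subsection{Stable and unstable information}
\begin{no}\label{Parameters}
We may assume that $1/\eta$ is an integer, and we put $\eps=\eta^3$. Fix $\lambda\in(\lambda_2,1)$. We choose an integer $t$ which is large in terms of $\eta$, and then $N_0$ large in terms of $t$. Set
\[
\tau=\lfloor(1-\lambda)t\rfloor,\qquad m=C_1t,\qquad R=N_0^{3/2},
\]
where $C_1$ is a large integer constant. Implied constants in $O(\cdot)$ do not depend on $\eta$, $t$ or $N_0$. We write $o(N)$ for terms which are bounded in terms of $\eta$ and $t$.

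Let $T$ be uniform in $[0,R]$, and given $T$ let $x$ have law $g_T\nu$. By Lemmas \ref{Basic} and \ref{Growth} and Oseledets' theorem, with probability at least $1-\eps$ we have
\begin{equation}\label{Good}
x\in X_t\quad\text{and}\quad\|A(g_t,x)^{\pm1}|_{V^0}\|<2^{\lambda t}.
\end{equation}
Let $\cQ=\cQ(x)$ consist of $\cB_m(x)$ and the cell of $g_tx$, and write $\alpha_r^+=\alpha_r(g_tx)$ and $\beta_r^+=\beta_r(g_tx)$. \emph{Entropies in which no point is displayed refer to $x$ and are conditioned on $T$ and $\cQ$.}
\end{no}

\begin{no}
If $C_1$ is large, then on an atom of $\cQ$ the map $g_t$ is given by a single transition map. Thus $\alpha(g_tx)$ is a projective function of $\alpha(x)$, and likewise for $\beta$. Up to a bounded factor, these two functions distort distances as their derivatives do at any one point of the atom. With $A=A(g_t,x)$, the derivatives are
\begin{equation}\label{Derivatives}
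4^t\oplus2^tA\ \text{ on }\ \R b\oplus V^0\qquad\text{and}\qquad4^{-t}\oplus2^{-t}A\ \text{ on }\ \R a\oplus V^0.
\end{equation}
The first has singular values in $[1,4^t]$ and determinant $2^{dt}$. The second has singular values in $[4^{-t},1]$ and determinant $2^{-dt}$. Hence, given $\cQ$, the variable $\alpha_r^+$ essentially determines $\alpha_r$, and $\beta_r$ essentially determines $\beta_r^+$. Under \eqref{Good} the singular values are at least $2^\tau$, respectively at most $2^{-\tau}$. Therefore, for $r\ge2m$,
\begin{equation}\label{Windows}
H(\alpha_{r+\tau}\mid\alpha_r^+)=O(\eps t),\qquad H(\beta_{r-\tau}\mid\beta_r^+)\le dt-(d-1)\tau+O(\eps t).
\end{equation}
For $r,r'\ge2m$ we define the \emph{unstable} and the \emph{stable information}
\[
\Gamma^+(r,r')=H(\alpha_r^+\mid\alpha_r,\beta_{r'}),\qquad\Gamma^-(r,r')=H(\beta_{r'}\mid\beta_{r'}^+,\alpha_r^+).
\]
\end{no}

\begin{lemma}\label{Plateau}
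There are a number $\gamma$ and integers $n\ge N_0$ and $N=n/\eps\le KN_0$, where $K$ depends only on $\eta$, with the following properties.
\begin{enumerate}[(i)]
\item $\Gamma^\pm(r,r')=\gamma+O(\eps t)$ for all $r,r'\in[n,N]$.
\item $\gamma\le H(\beta_{2m}\mid\beta_{2m}^+,\alpha_N)+O(\eps t)$.
\item $I(\alpha_N;\beta_N)=O(\eps N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expanding $H(\alpha_r^+,\beta_{r'})$ in two ways, we find that
\[
\Gamma^+(r,r')-\Gamma^-(r,r')=H(\alpha_r^+,\beta_{r'}^+)-H(\alpha_r,\beta_{r'})+O(1).
\]
Let $F(T)$ be the entropy of $(\cB_m,\alpha_r,\beta_{r'})$ under $g_T\nu$, so that $F=O(r+r')$. The triple $(\cQ,\alpha_r,\beta_{r'})$ and the triple $(\cB_m,\alpha_r,\beta_{r'})(x)$ essentially determine each other. Since $r,r'\ge2m$ and $g_t$ is isometric in the flow direction, the same holds for $(\cQ,\alpha_r^+,\beta^+_{r'})$ and $(\cB_m,\alpha_r,\beta_{r'})(g_tx)$. The difference above is thus $\frac1R\int_0^R(F(T+t)-F(T))\dd T+O(1)$, and so
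\[
\Gamma^+(r,r')=\Gamma^-(r,r')+O(1)\qquad(2m\le r,r'\le R/t).
\]
Now $\Gamma^+$ decreases in $r'$ and $\Gamma^-$ decreases in $r$. Hence both decrease in both variables, up to $O(1)$. They take values in $[0,dt+O(1)]$. Among the first $2d/\eps+2$ numbers $N_0\eps^{-i}$ there are consequently two consecutive ones $n<N$ with $\Gamma^+(n,n)-\Gamma^+(N,N)\le\eps t$. With $\gamma=\Gamma^+(N,N)$ we obtain (i). We also obtain $\gamma\le\Gamma^-(N,2m)+O(1)$, which implies (ii).

By \eqref{Windows} and (i), for $r\in[n,N]$ we have
\[
I(\alpha_{r+\tau};\beta_N\mid\alpha_r,\beta_n)\le\Gamma^+(r,n)-\Gamma^+(r,N)+O(\eps t)=O(\eps\tau).
\]
Summing over $r=n,n+\tau,\dots$ gives $I(\alpha_N;\beta_N\mid\alpha_n,\beta_n)=O(\eps N)$. As $H(\alpha_n,\beta_n)=O(\eps N)$, this proves (iii).
\end{proof}

\subsection{A random subspace}
\begin{construction}\label{Sampling}
Let $s_1,s_2,\dots$ be independent and uniform in $[0,1]$, and set $y_i=u_{s_i}x$. Given $T$, each $y_i$ has the same law as $x$. Let $y_i'$ be a random point which is distributed according to the conditional law of $y_i$ given $(T,\cQ(y_i),\alpha_N(y_i))$, and which given these data is independent of everything else. We transport its imaginary part $b_i'$ to $V_x$, first through the cell of $y_i$ and then along the horocycle.

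Put $W_0=\Pi(x)$, and let $W_i=W_{i-1}+\R b_i'$ if $\dist(b_i',W_{i-1})>2^{-2m}$ and $W_i=W_{i-1}$ otherwise. The dimension jumps at most $d$ times. We can thus fix $k\le1/\eta$ such that
\begin{equation}\label{NoJump}
\bP\big(\dist(b_{k+1}',W_k)>2^{-2m}\big)\le d\eta.
\end{equation}
Let $J\subset\{1,\dots,k\}$ be the set of jumps up to step $k$, and put
\[
W=W_k,\qquad j=|J|=\dim(W\cap V^0_x),\qquad y=y_{k+1},\qquad\chi=\chi_t(y,W\cap V^0_x).
\]
The parameter $s_{k+1}$ is independent of $(x,W)$. Hence \eqref{Good} gives
\begin{equation}\label{ChiPositive}
\bE\chi\ge\tfrac12\lambda_2t\cdot\bP(0<j<d-2)-O(\eps t).
\end{equation}
Let $\cK$ consist of $T$, $J$, $\cQ(x)$ and, for $i\le k+1$, of $\cQ(y_i)$ and the transition map from the cell of $x$ to that of $y_i$. Then $H(\cK\mid T)=o(N)$. We set
\[
\cG=\big(\cK,\beta_N(x),\beta_N(y_1'),\dots,\beta_N(y_k')\big).
\]
For a subspace $E\subset V_x$ we write $[E]$ for its position in the Grassmannian, recorded in the basis of the cell of $x$ to precision $2^{-N}$.
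\end{construction}

The next lemma says that the unstable coordinate is spread out along $W$. This is where the $U$-invariance of $\nu$ interacts with the stable direction.

\begin{lemma}\label{Saturation}
\begin{enumerate}[(i)]
\item $I(\alpha_N(y_i);\cG\mid T)=O(\eta^2N)$ for $i\le k+1$.
\item $H(\alpha_N(y)\mid\cG,[W])\ge N\,\bE(j+1)-O(\eta N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\Xi=(x,s_1,\dots,s_{k+1})$ and $\Upsilon=(\cQ(y_i'),\beta_N(y_i'))_{i\le k}$. Given $T$ and $\Xi$, the entries of $\Upsilon$ are independent, and the law of the $i$th entry depends only on $T$, $\cQ(y_i)$ and $\alpha_N(y_i)$. Hence
\[
I(\Xi;\Upsilon\mid T)\le k\,I(\alpha_N;\beta_N)+o(N).
\]
Given $\cK$, the variables $\beta_N(x)$ and $\beta_N(y_i)$ essentially determine each other. The information in (i) is therefore at most $(k+1)I(\alpha_N;\beta_N)+o(N)$, and Lemma \ref{Plateau}(iii) applies.

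(ii) Write $\Pi=\Pi(x)$. A point with law $g_T\nu$ can be realized as $u_sx'$ with $s\in[0,1]$ uniform and independent of $x'$. Since $u_s$ preserves $\beta$ and $\Pi$, we get $H(\alpha_N\mid\beta_N,[\Pi])\ge N-o(N)$. We apply this to $y_i'$, and put $\Pi_i'=\Pi(y_i')$. Note that $\alpha_N(y_i')=\alpha_N(y_i)$, and that this variable and $\cG$ essentially determine $[\Pi_i']$. Conditioning on $\cG$ thus costs at most the information in (i), so that
\begin{equation}\label{OneDirection}
H(\alpha_N(y_i)\mid\cG,[\Pi_i'])\ge N-O(\eta^2N)\qquad(i\le k).
\end{equation}
Given $[\Pi_i']$, the point $\alpha(y_i)$ is confined to a neighbourhood of a line. On every atom of $\cG$ the entropy in \eqref{OneDirection} is therefore at most $N$, up to errors of mean $O(1)$. It follows that the atoms with $i\in J$ contribute at least $N\,\bP(i\in J)-O(\eta^2N)$.

We now work on a fixed atom of $\cG$, and denote entropy on it by $H_*$. The vectors $a$, $b$ and $b'_i$ with $i\in J$ are linearly independent, with volume at least $2^{-Cm}$. Sums and intersections of the subspaces below can thus be computed with a loss of precision whose logarithm has mean $o(N)$, and we omit the resulting errors. We use the following form of submodularity: if $\xi_1$ and $\xi_2$ jointly determine $\xi$ and each of them determines $\xi'$, then $H_*(\xi)+H_*(\xi')\le H_*(\xi_1)+H_*(\xi_2)$.

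For $i\in J$ let $E_i=\Pi+\R b_i'$. The lines $\Pi$ and $\Pi_i'$ meet in $\alpha(y_i)$, and each of them determines $E_i$. Hence
\[
H_*([\Pi])-H_*([E_i])\ge H_*(\alpha_N(y_i))-H_*([\Pi_i'])=H_*(\alpha_N(y_i)\mid[\Pi_i']).
\]
Similarly, $W_{i-1}$ and $E_i$ meet in $\Pi$, and each of them determines $W_i$. Hence
\[
H_*([W_{i-1}])-H_*([W_i])\ge H_*([\Pi])-H_*([E_i]).
\]
We sum over $i\in J$ and average over the atoms. Since $k\le1/\eta$, this yields
\[
H([\Pi]\mid\cG,[W])\ge N\,\bE j-O(\eta N).
\]
Finally, $H(\alpha_N(y)\mid\cG,[\Pi])\ge N-o(N)$, because $s_{k+1}$ is independent of all the data in $\cG$ other than $\cK$. Given $\cG$, the point $\alpha(y)$ determines $\Pi$, which determines $W$. Adding the two bounds gives (ii).
\end{proof}

\subsection{Comparison of the two entropies}
We estimate $\gamma$ from above using the stable direction, and from below using the unstable direction. The term $\chi$ enters with opposite signs.

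\begin{lemma}\label{Upper}
We have $\gamma\le\bE(2t+jt-\chi)+O(\eta t)$.
\end{lemma}
\begin{proof}
We evaluate the entropy in Lemma \ref{Plateau}(ii) at the point $y'=y'_{k+1}$. Given $T$, $\cQ(y)$ and $\alpha_N(y)$, this point is independent of $(y,W)$. So we may condition on $y$ and $W$ without changing the entropy.

The variable $\beta^+_{2m}(y')$ confines $\beta(y')$ to an ellipsoid, namely the preimage of a ball of radius $2^{-2m}$ under the second map in \eqref{Derivatives}. This ellipsoid contains a ball of the same radius and meets about $2^{dt}$ cubes of level $2m$. Outside the event in \eqref{NoJump}, the point $\beta(y')$ is moreover within $2^{-2m}$ of the projective subspace defined by $W$. The tangent space of the latter at $\beta(y)$ is $\R a(y)\oplus(W\cap V^0)$, and on it the second map in \eqref{Derivatives} multiplies volumes by $2^{-2t-jt+\chi}$. Thus only about $2^{2t+jt-\chi}$ cubes remain possible. The exceptional event contributes $O(\eta t)$.
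\end{proof}

\begin{lemma}\label{Lower}
We have $\gamma\ge\bE(2t+jt+\chi)+\eps_0\tau\,\bP(j=0)-O(\eta t)$.
\end{lemma}
\begin{proof}
In this proof all variables $\alpha_r$ and $\alpha_r^+$ refer to the point $y$. Averages over $r$ are taken over the integers in $[n,N-2t]$, which comprise all but a proportion $O(\eps)$ of $[0,N]$. Since $\cG$ essentially determines $\cQ(y)$ and $\beta_N(y)$, Lemma \ref{Plateau}(i) gives
\begin{equation}\label{Split}
\gamma\ge H(\alpha_r^+\mid\alpha_r,\cG,[W])+I(\alpha_r^+;[W]\mid\alpha_r,\cG)-O(\eps t).
\end{equation}

Consider the first term. By Lemma \ref{Saturation}(ii) and the chain rule, the average of $H(\alpha_{r+2t}\mid\alpha_r,\cG,[W])$ over $r$ is at least $2t\,\bE(j+1)-O(\eta t)$. On the other hand, $[W]$ confines $\alpha(y)$ to within $2^{-N}$ of an affine subspace of dimension $j+1$, with tangent space $\R b\oplus(W\cap V^0)$. On this space the first map in \eqref{Derivatives} multiplies volumes by $2^{2t+jt+\chi}$, and its singular values are at most $4^t$. Counting cubes, we obtain
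\[
H(\alpha_{r+2t}\mid\alpha_r^+,\alpha_r,\cG,[W])\le2t\,\bE(j+1)-\bE(2t+jt+\chi)+O(1).
\]
Subtracting, we see that the first term in \eqref{Split} has average at least $\bE(2t+jt+\chi)-O(\eta t)$.

By \eqref{Windows}, the second term is at least $I(\alpha_{r+\tau};[W]\mid\alpha_r,\cG)-O(\eps t)$. By the chain rule, its average is at least
\[
\frac\tau N\,I(\alpha_N;[W]\mid\cG)-O(\eps t).
\]
This mutual information is a sum of non-negative contributions from the atoms of $\cG$. We keep only the atoms with $j=0$. By Corollary \ref{AlphaDim} and since $H(\cK\mid T)=o(N)$, the event $\{j=0\}$ contributes at least $(1+\eps_0)N\,\bP(j=0)-O(\eta N)$ to $H(\alpha_N\mid\cK)$. By Lemma \ref{Saturation}(i), the same is true for $H(\alpha_N\mid\cG)$. On this event $W$ defines a line, so its contribution to $H(\alpha_N\mid\cG,[W])$ is at most $N\,\bP(j=0)+O(1)$. Hence $I(\alpha_N;[W]\mid\cG)\ge\eps_0N\,\bP(j=0)-O(\eta N)$, and the lemma follows.
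\end{proof}

\begin{proof}[Proof of Proposition \ref{Typical}]
Lemmas \ref{Upper} and \ref{Lower} give $2\bE\chi+\eps_0\tau\,\bP(j=0)\le O(\eta t)$. By \eqref{ChiPositive} we conclude that $j=d-2$ with probability $1-O(\eta)$. Now Lemmas \ref{Saturation}(ii) and \ref{Lower} show that
\[
H(\alpha_N\mid\beta_N)\ge(d-1)N-O(\eta N)\quad\text{and}\quad\gamma\ge dt-O(\eta t).
\]
For $r\in[n,N]$ we have $\Gamma^-(r,r)\le H(\beta_{r-\tau}\mid\beta_r^+)+H(\beta_r\mid\beta_{r-\tau})$. By \eqref{Windows} and Lemma \ref{Plateau}(i), this implies $H(\beta_r\mid\beta_{r-\tau})\ge(d-1)\tau-O(\eta t)$. Summation over $r$ gives $H(\beta_N)\ge(d-1)N-O(\eta N)$.

Since $\nu$ is smooth, we can write $x=g_\sigma x'$ with $\sigma\in[0,1]$ uniform and independent of $(T,x')$. The point $x'$ essentially determines $\alpha_N$ and $\beta_N$, whereas $\cB_N(x)$ still has entropy $N-O(1)$ given $x'$. Thus the average of $H(g_T\nu,N)$ over $T$ is at least $(2d-1)N-O(\eta N)$, and some $T$ has the required property.
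\end{proof}

\section{Persistence of entropy}\label{SecPersist}

\begin{no}
Proposition \ref{Typical} gives no control over the time $T$. To pass to a prescribed time we show that entropy, once averaged over scales, can hardly decrease. Fix a smooth probability density $\omega$ with support in $[1,2]$, and define the \emph{defect}
\[
\Delta_n(\nu)=\int\omega(u)\big(Dnu-H(\nu,nu)\big)\dd u.
\]
By \eqref{Crude},
\begin{equation}\label{DefectBounds}
Dn-H(\nu,n)-O(1)\le\Delta_n(\nu)\le2Dn-H(\nu,2n)+O(1).
\end{equation}
\end{no}

\begin{proposition}\label{Persistence}
For all $\nu\in\cF$, all large $n$ and $0\le t\le cn$ we have $\Delta_n(g_t\nu)\le\Delta_n(\nu)+C$.
\end{proposition}

\subsection{A convexity property of entropy}
\begin{no}
Let $\xi$ be a bounded random vector in a real vector space of fixed dimension. For a positive definite quadratic form $p$, let $\zeta_p$ be an independent Gaussian vector which is standard with respect to $p$. We set
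\[
\Phi(p)=I(\xi;\xi+\zeta_p),\qquad\Phi_n(p)=\int\omega(u)\,\Phi(4^{nu}p)\dd u.
\]
These are smooth functions on the symmetric space of positive definite forms. Up to $O(1)$, the number $\Phi(p)$ is the entropy of the unit $p$-cube containing $\xi$. Indeed, this cube and $\xi+\zeta_p$ differ by a bounded amount in mean square.
\end{no}

\begin{lemma}\label{Convexity}
The Hessian of $\Phi_n$ is bounded below by $-C/n$, uniformly in $\xi$.
\end{lemma}
\begin{proof}
Every geodesic lies in a flat of forms $\sum_i4^{v_i}\xi_i^2$, and we regard $\Phi$ as a function of $v=(v_i)$. Raising $v_i$ by $h>0$ lowers the differential entropy of $\zeta_p$ by $h$ and does not raise that of $\xi+\zeta_p$. It also cannot lower the mutual information. So $0\le\partial_i\Phi\le1$.

Raising $v_i$ is equivalent to making an additional, independent noisy observation of $\xi_i$. Observations are independent given $\xi$, so the information gained from one of them decreases when others are added. So $\partial_i\partial_l\Phi\le0$ for $i\ne l$. With $\partial=\sum_l\partial_l$ it follows that, for every direction $(h_i)$,
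\[
\sum_{i,l}h_ih_l\,\partial_i\partial_l\Phi=\sum_ih_i^2\,\partial\partial_i\Phi-\frac12\sum_{i\ne l}(h_i-h_l)^2\,\partial_i\partial_l\Phi\ge\sum_ih_i^2\,\partial\partial_i\Phi.
\]
We evaluate this at $v+nu(1,\dots,1)$, integrate against $\omega(u)$, and integrate by parts. The result is at least $-n^{-1}\|\omega'\|_1\sum_ih_i^2$.
\end{proof}

\subsection{Harmonicity}
\begin{proof}[Proof of Proposition \ref{Persistence}]
We may assume that $t\ge1$. Let $m=C_1t$ as before, and take $c$ so small that $2m\le n$. For each atom $Q$ of $\cB_m$ choose a point $x_Q\in Q$. Let $\xi_Q$ be the vector $(a,b)$ with law $\nu(\,\cdot\mid Q)$, regarded as an element of $\R^2\otimes H^1(\Sigma;\R)$. Let $\Phi^Q$ and $\Phi_n^Q$ be the associated functions. For $g\in G$, let $p_Q(g)$ be the pullback under $g$ of the tensor product of the Euclidean form with the Hodge form at $gx_Q$.

If $\|g\|\le2^t$, then $g$ acts on $Q$ by a single linear map, and the Hodge norm is constant on $gQ$ up to a bounded factor. For $r\ge2m$, the variable $\cB_r(gx)$ therefore agrees with the pair consisting of $Q$ and the unit $4^rp_Q(g)$-cube containing $\xi_Q$, up to $(\ell(x)\ell(gx))^C$ possibilities. Consequently,
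\begin{equation}\label{Linearized}
H(g\nu,r)=H(\nu,m)+\sum_Q\nu(Q)\,\Phi^Q(4^rp_Q(g))+O\Big(\int\log\ell\dd(g\nu)\Big).
\end{equation}

The map $g\mapsto p_Q(g)$ descends to the hyperbolic plane $\mathrm{SO}(2)\backslash G$. Its first tensor factor is totally geodesic. Its second factor is the period map of a Teichm\"uller disc. This is holomorphic, hence harmonic, with values in the Siegel upper half space, which is totally geodesic in the space of forms. The tensor product of forms is a totally geodesic map as well. Thus $p_Q$ is harmonic, and its derivative is bounded since $\|A(g,x)^{\pm1}\|\le\|g\|$.

By Lemma \ref{Convexity}, the Laplacian of $\Phi_n^Q\circ p_Q$ is at least $-C/n$. By Green's formula, the mean of this function over the circle $\theta\mapsto g_tk_\theta$ is at least its value at the centre minus $Ct/n$.

It remains to pass from circles to $g_t$. Factoring $k_\theta$ into a lower triangular matrix and an element of $U$, we see that
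\[
g_tk_\theta\nu=h_\theta g_t\nu\quad\text{with}\quad\|h_\theta\|\le C/\cos^2\theta.
\]
In particular, $\log\|h_\theta\|$ has bounded mean. So the error term in \eqref{Linearized} has bounded mean over the circle. By \eqref{Crude}, the mean of $H(g_tk_\theta\nu,r)$ equals $H(g_t\nu,r)+O(1)$. We now integrate \eqref{Linearized} over the circle and over $r=nu$, and compare with the case $g=1$.
\end{proof}

\section{Equidistribution and counting}\label{SecProofs}

\subsection{Rigidity of admissible sets}
The last ingredient is that a failure of equidistribution forces a definite defect at an earlier time.

\begin{lemma}\label{Gap}
Assume that the projection of $\nu\in\cF$ to $\cH$ is not $\mu$. Then there are $c',c''\in(0,1)$, depending on $\nu$, such that $H(g_{-c'n}\nu,n)\le(D-c'')n$ for all large $n$.
\end{lemma}
\begin{proof}
Choose $f\in C_c^\infty(\cH)$ with $\nu(f_0)=3\rho>0$, where $f_0=f-\mu(f)$. Let $t=c'n$ and $F(x)=\int_0^1f_0(g_tu_sx)\dd s$. Constants in this proof may depend on $f$ and $\rho$. By $U$-invariance, $\int F\dd(g_{-t}\nu)=3\rho$. Since $F$ is bounded and $\cF$ is tight, there is a compact set, independent of $n$, in which $\{F>2\rho\}$ has $g_{-t}\nu$-measure at least $c$.

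By (Q6), we have $\|F\|_{L^2(\mu)}^2\le C2^{-ct}$, and thus $\mu(F>\rho)\le C2^{-ct}$. If $c'$ is small, then on our compact set $F$ varies by less than $\rho$ on balls of radius $2^{-n}$. So the part of $\{F>2\rho\}$ in this set is covered by $C2^{Dn-ct}$ atoms of $\cB_n$. Conditioning on the union of these atoms and its complement gives $H(g_{-t}\nu,n)\le Dn-c^2t+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By Lemma \ref{Basic} we may assume that $d>2$. Let $\nu\in\cF$ be smooth, and suppose that it does not project to $\mu$. Let $c',c''$ be as in Lemma \ref{Gap}, let $\eta$ be small in terms of $c''$, and let $N_0$ be large. Put $R=N_0^{3/2}$.

We apply Proposition \ref{Typical} to $g_{-2R}\nu$ and set $n=N/2$. By \eqref{DefectBounds} we obtain a time $T\in[-2R,-R]$ with $\Delta_n(g_T\nu)\le C\eta n$. Since $n\le KN_0$, we have $T<-c'n$. The time $-c'n$ is reached from $T$ in $O(R/n)=O(n^{1/2})$ steps of Proposition \ref{Persistence}. Hence
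\[
\Delta_n(g_{-c'n}\nu)\le C\eta n+O(n^{1/2}).
\]
By Lemma \ref{Gap} and \eqref{DefectBounds}, the left-hand side is at least $c''n-O(1)$. This is a contradiction.

Thus $\int_0^1g_\sigma\nu_0\dd\sigma=\mu$ for every $\nu_0$ in the original admissible set on $\cM$. By the Mautner phenomenon, $\mu$ is $U$-ergodic, hence extremal among $U$-invariant probability measures. It follows that $g_\sigma\nu_0=\mu$ for almost all $\sigma$, and so $\nu_0=\mu$.
\end{proof}

\subsection{Circles}
\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $\mu_t$ be the law of $g_tk_\theta x$ for uniform $\theta$. Let $\cF$ be the closed convex hull of the set of limit points of $\mu_t$ as $t\to\infty$. By (Q2), it is a compact set of probability measures on $\cM$, on which $\int\ell\dd\nu$ is bounded. It is clearly invariant under $g_t$. Its elements are $U$-invariant, because $u_sg_tk_\theta=(1+o(1))\,g_tk_{\theta-4^{-t}s}$.

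By (Q1), the elements of $\cF$ vanish on every proper affine invariant submanifold of $\cM$, so that $\mu$ is the only possible $P$-invariant element. There is such an element by averaging. Thus $\cF$ is admissible, and Theorem \ref{ThmC} shows that $\mu_t\to\mu$.

If $\varphi$ is a continuous probability density on the circle, then every limit of the circles weighted by $\varphi$ is a $U$-invariant probability measure dominated by $C\mu$. By ergodicity it equals $\mu$. The general case follows by linearity and approximation in $L^1$.
\end{proof}

\subsection{Hitting time sets}
The passage from circles to counting is due to Eskin and Masur \cite{EMa}. We recall it for completeness.

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $f$ be continuous with compact support in the upper half-plane. By \cite[Theorem 5.1]{EMa} we have $|Sf|\le C_f\,\ell^{1+\kappa/2}$. On $\cM$, the function $Sf$ is continuous at every surface whose parallel saddle connections remain parallel under all small deformations in $\cM$, and hence $\mu$-almost everywhere. Theorem \ref{ThmB}, (Q2) and the Siegel formula therefore give
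\[
\sum_{v\in\Hol(x)}\int_0^{2\pi}f(g_tk_\theta v)\dd\theta\xrightarrow{t\to\infty}2\pi c(\cM)\int_{\R^2}f.
\]
Let $F(\rho)=\int_\R f(\xi,\rho)\dd\xi$. With $\rho=2^{-t}|v|$, the inner integral on the left vanishes unless $\rho$ lies in a fixed compact subset of $(0,\infty)$. There it equals $4^{-t}(F(\rho)/\rho+o(1))$, uniformly in $v$. In view of Masur's quadratic upper bound \cite{Ma}, the measures $4^{-t}\sum_{v}\delta_{2^{-t}|v|}$ thus converge vaguely on $(0,\infty)$ to $2\pi c(\cM)\rho\dd\rho$. The same bound shows that no mass accumulates at $0$. Evaluating on $(0,1]$ proves the asymptotic formula. The argument applies verbatim to saddle connections or cylinders counted with multiplicity.
\end{proof}

\end{document}
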